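\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theoint}{Theorem}
\renewcommand{\thetheoint}{\Alph{theoint}}
\newtheorem{corint}[theoint]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{On the delocalization of Hecke eigenfunctions in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
\subsection{Statement of the results}
The eigenfunctions of a chaotic system are expected to spread out, and the sup-norm problem is one test of this expectation. On a compact quotient of $SL_n(\R)/SO(n)$, an $L^2$-normalized Maass form of Laplace eigenvalue $\lambda$ satisfies P.~Sarnak's local bound $\|\Phi\|_\infty\ll\lambda^{n(n-1)/8}$ (\cite{Sa}). For Hecke eigenfunctions, H.~Iwaniec and P.~Sarnak saved a power of $\lambda$ when $n=2$ (\cite{IS}). R.~Holowinsky, K.~Nowland, G.~Ricotta and E.~Royer obtained the saving $1/76$ on compact sets for a class of $SL_3(\Z)$ forms (\cite{HNRR}). Savings in arbitrary rank are due to V.~Blomer and P.~Maga (\cite{BM}), S.~Marshall (\cite{Ma2}) and R.~Toma (\cite{To}). See \cite{BHMM} for non-spherical forms.

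Each of these results says that $\Phi$ cannot concentrate in one specific extremal way. The same is true of the bounds for the mass of a tube due to J.~Bourgain and E.~Lindenstrauss (\cite{BL}) and to L.~Silberman and A.~Venkatesh (\cite{SV}). They leave open whether $\Phi$ can live on \emph{some} set of polynomially small volume. On the modular surface, H.~Ki's $L^4$ bound (\cite{Ki}) shows that it cannot. In higher rank, we know of no such result in the literature.

We answer this question for every Hecke eigenfunction on a division algebra of odd prime degree, in all aspects simultaneously. Let $D$ be a central division algebra over $\Q$ of odd prime degree $n$. Let $G=PGL_1(D)$ and
\[
X=G(\Q)\backslash G(\mathbb{A}),
\]
with its probability measure. One has $G(\R)\simeq SL_n(\R)$, so the case $n=3$ gives compact quotients of the symmetric space studied in \cite{HNRR}. We say that $\Phi\in L^2(X)$ has \emph{complexity at most $T$} if it is right-invariant under a principal congruence subgroup $K(N)$ with $N\leq T$ and
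\[
\forall g\in G(\R),\quad \|\Phi(\cdot\, g)-\Phi\|_2\leq T\,d(g)\,\|\Phi\|_2,
\]
where $d(g)$ is the distance from $g$ to the identity. It is a \emph{Hecke eigenfunction} if it is an eigenfunction of the Hecke operators at the primes dividing neither $N$ nor the discriminant of $D$. A Hecke--Maass form of level $N$ has complexity $O(N+\sqrt{\lambda})$, but $\Phi$ may be any smooth vector in any automorphic representation.

\begin{theoint}\label{thA}
There exists $c=c(n)>0$ with the following property. Let $0<\delta\leq1$ and let $\Phi$ be an $L^2$-normalized Hecke eigenfunction on $X$ of complexity at most $T$. For every measurable $S\subset X$ with $\vol(S)\leq T^{-\delta}$, one has
\[
\int_S|\Phi|^2\ll_{D,\delta}T^{-c\delta^3}.
\]
\end{theoint}

The set $S$ is arbitrary and $\delta$ may be arbitrarily small. Nothing is assumed about the Hecke eigenvalues, the ramification or the spectral parameter.

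\begin{corint}\label{corB}
There exist $C,\sigma_0>0$, depending only on $n$, such that every $\Phi$ as above satisfies
\[
\|\Phi\|_1\gg_{D,\epsilon}T^{-\epsilon}\quad\text{and}\quad\|\Phi\|_{2+\sigma}\ll_{D,\sigma}T^{C\sigma^{3/2}}
\]
for all $\epsilon>0$ and $0<\sigma\leq\sigma_0$.
\end{corint}

The first bound is optimal up to $\epsilon$. For comparison, take a Maass form of fixed level and regular parameter. S.~Marshall's local bounds (\cite{Ma1}) give $\|\Phi\|_1\gg T^{-n(n-1)/8}$, and an exponent of order $\sigma$ for $\|\Phi\|_{2+\sigma}$.

Theorem \ref{thA} also brings arithmetic quantum unique ergodicity down to nearly the wavelength. Let $\mathrm{Av}_s$ be the operator of averaging over balls of radius $s$ in $SL_n(\R)/SO(n)$.

\begin{theoint}\label{thC}
Let $0<\beta<1$. There exists $\eta=\eta(n,\beta)>0$ such that every $L^2$-normalized Hecke--Maass form $\Phi$ on $X$ of level $N$ and eigenvalue $\lambda$ satisfies
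\[
\left\|\mathrm{Av}_s|\Phi|^2-\mathrm{Av}_{s'}|\Phi|^2\right\|_1\ll_{D,N,\beta}(s')^{\eta}\qquad\text{for }\lambda^{-(1-\beta)/2}\leq s\leq s'\leq1.
\]
\end{theoint}

Consequently, if $|\Phi|^2\to1$ weakly along a sequence of fixed level, then $\|\mathrm{Av}_s|\Phi|^2-1\|_1\to0$ uniformly in this range of $s$. By \cite{SV}, this applies to every non-degenerate sequence of level one. For the modular surface, P.~Humphries proved equidistribution in almost every ball at these scales under the Lindel\"of hypothesis (\cite{Hu}).

Finally, Theorem \ref{thA} contains a power saving in the sup-norm problem.

\begin{theoint}\label{thD}
There exists $\eta=\eta(n)>0$ with the following property. Let $K(N)\subset J\subset K(1)$ be a subgroup of index $V\geq N$ in $K(1)$. Every $L^2$-normalized $J$-invariant Hecke--Maass form $\Phi$ on $X$ of eigenvalue $\lambda$ satisfies
\[
\|\Phi\|_\infty\ll_D V^{1/2-\eta}(1+\lambda)^{n(n-1)/8-\eta}.
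\]
\end{theoint}

For unit groups of orders this is due to R.~Toma (\cite{To}), with explicit exponents. Our exponents are very small and we do not compute them. We also do not treat $SL_3(\Z)$, for which both Proposition \ref{subgroups} and Proposition \ref{spectral} fail.

The proof does not use the pre-trace formula. If $\Phi$ had significant mass on a small set, that set would contain many Hecke edges $(x,xg)$. We show that it would then contain many \emph{Hecke squares} $(x,xg,xt,xgt)$, where $g$ and $t$ belong to different primes $q$ and $p$. In other words, moving along $q$-edges would tend to preserve a sparse set of $p$-neighbours. But long paths of $q$-edges act on these neighbours through elements of $G(\Q)$, and for most $p$ these elements expand modulo $p$.

The expansion comes from the method of J.~Bourgain and A.~Gamburd (\cite{BoG}). The idea of gaining uniformity by discarding a few primes appears in the work of E.~Breuillard and A.~Gamburd (\cite{BrG}) and of O.~Becker and E.~Breuillard (\cite{BB}).

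\subsection{Organization of the paper}
Section \ref{s2} recalls what is needed about $G$, and Section \ref{s3} introduces the Hecke operators. Sections \ref{s4} and \ref{s5} contain the expansion result and the counting lemma needed to apply it. Hecke squares are bounded in Section \ref{s6}. Theorem \ref{thA} and Corollary \ref{corB} are proved in Section \ref{s7}, and Theorems \ref{thC} and \ref{thD} in Section \ref{s8}.

\subsection*{Notations}
Up to Section \ref{s7}, $\delta$ is fixed, $T$ is large in terms of $D$ and $\delta$, and
\[
P=T^{\delta/(8n)},\qquad\theta=1/(n^2+1).
\]
Implied constants may depend on $D$, $\delta$ and an arbitrarily small $\epsilon>0$. The positive constants $c,c_i,C_i$ and the exponents written $O(1)$ depend only on $n$. The value of $c$ may change between occurrences.

\section{Background on division algebras}\label{s2}
Fix a maximal order $\cO$ of $D$. Let $K_p$ be the image of $\cO_p^\times$ in $G_p=G(\Q_p)$, and let $K(N)$ be the image of the units of $\widehat{\cO}$ congruent to $1$ modulo $N$. A prime is \emph{good} if it divides neither $N$ nor the discriminant. For such a prime, $G_p\simeq PGL_n(\Q_p)$ and $K_p\simeq PGL_n(\Z_p)$, and we give $K_p$ measure one. The Riemannian metric on $G(\R)$ is left-invariant and right-$SO(n)$-invariant.

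By Eichler's theorem, $G(\mathbb{A})=G(\Q)G(\R)K(1)$. Hence $G(\Q)$ has a fundamental domain $\mathfrak{F}=\mathfrak{F}_\infty\times K(1)$ with $\mathfrak{F}_\infty\subset G(\R)$ bounded. For $x\in\mathfrak{F}$ and a finite adelic point $g$, we define $\gamma(x,g)\in G(\Q)$ by
\[
xg\in\gamma(x,g)\,\mathfrak{F}.
\]

Since $n$ is prime, each non-central element of $D$ generates a field $E$ of degree $n$. We call $Z=E^\times/\Q^\times$ a \emph{torus}. Every non-trivial element of $G(\Q)=D^\times/\Q^\times$ lies in exactly one torus. The next fact is well known (compare \cite{GG}).

\begin{proposition}\label{subgroups}
A subgroup $\Delta$ of $G(\Q)$ which is not Zariski dense has a subgroup of index at most $C_0$ contained in a torus.
\end{proposition}
\begin{proof}
Torsion subgroups of $GL_{n^2-1}(\Q)$ have bounded order. We may therefore assume that $\Delta$ contains an element $\gamma$ of infinite order, in a torus $Z=E^\times/\Q^\times$. The Galois action on the $n$ embeddings of $E$ is transitive, so it contains an $n$-cycle, say $i\mapsto i+1$ modulo $n$. This cycle acts irreducibly on the character group of $Z$ tensored with $\Q$. Thus the powers of $\gamma$ are Zariski dense in $Z$.

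Over $\overline{\Q}$, the Lie algebra of the closure of $\Delta$ is then the sum of that of $Z$ and of a Galois-stable set of root spaces. If the root $(i,j)$ occurred, all the roots $(i+m,j+m)$ would occur, and these generate $\mathfrak{sl}_n$. So no root occurs and $\Delta$ normalizes $Z$. It follows that $[\Delta:\Delta\cap Z]\leq|\mathrm{Aut}(E)|\leq n$.
\end{proof}

\section{The Hecke algebra}\label{s3}
\subsection{Constructing an amplifier}
Let $p$ be good and $d_p=(p^n-1)/(p-1)$. View $G_p/K_p$ as the set of homothety classes of lattices, and let $U_p$ be the sum over the $d_p$ sublattices of index $p$. Let $b_p$ be the function on $G_p$ equal to
\begin{itemize}
\item $d_p^{-1/2}$ on the two double cosets of $\mathrm{diag}(p^{\pm1},1,\dots,1)$,
\item $d_p^{-1}$ on the double coset of $\mathrm{diag}(p,1,\dots,1,p^{-1})$,
\end{itemize}
and zero elsewhere. It is invariant under inversion. On $K_p$-invariant functions, the operator $B_pu(x)=\int_{G_p}u(xt)b_p(t)\,dt$ is
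\[
B_p=d_p^{-1/2}(U_p+U_p^\ast)+(d_p^{-1}U_p^\ast U_p-1).
\]
If $U_p\Phi=d_p^{1/2}z\Phi$, the triangle inequality on each double coset gives
\begin{equation}\label{sub}
B_p|\Phi|\geq\left(2|z|+\bigl||z|^2-1\bigr|\right)|\Phi|\geq|\Phi|.
\end{equation}
This is the Hecke relation behind the amplifier of \cite{HNRR}, used pointwise as in \cite{BL,SV}. We call $h\geq0$ a \emph{subeigenfunction} if $B_ph\geq h$ for all good $p$.

Let $\cQ$ and $\cP$ be the sets of good primes in $(P/2,P]$ and $(P,2P]$. Both have cardinality $\asymp P/\log P$. Define
\[
A=\frac1{|\cQ|}\sum_{q\in\cQ}B_q,\qquad B=\frac1{|\cP|}\sum_{p\in\cP}B_p.
\]
We write $Au(x)=\int u(xg)\,da(g)$ and $Bu(x)=\int u(xt)\,db(t)$. The measures $a$ and $b$ are symmetric and have mass at most $P^n$. Their supports commute elementwise.

Let $Y_p$ be the disjoint union of the sets of hyperplanes, of lines, and of incident line--hyperplane pairs in $\F_p^n$. These three sets are orbits of $PSL_n(\F_p)$, of sizes $\asymp p^{n-1}$, $p^{n-1}$ and $p^{2n-3}$. There is a $K_p$-equivariant map
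\begin{equation}\label{flag}
\mathrm{supp}(b_p)/K_p\longrightarrow Y_p.
\end{equation}
It is the obvious one on the first two double cosets. On the third, it sends a lattice $\mathcal{L}$ of covolume one to the reductions modulo $p$ of $p\mathcal{L}$ and of $\mathcal{L}\cap\Z_p^n$.

\subsection{Spectral bounds}
A function $u\geq0$ on $X$ is \emph{regular} if it is $K(N)$-invariant and
\begin{equation}\label{reg}
\forall x\in X,\ \forall g\in G(\R),\quad u(xg)\leq e^{T^3d(g)}u(x).
\end{equation}
This implies $\|u\|_{H^1}\ll T^3\|u\|_2$ and $\|u\|_\infty\ll T^{O(1)}\|u\|_2$.

\begin{proposition}\label{spectral}
If $u$ is regular then
\begin{align}
\|Au\|_2+\|Bu\|_2&\ll T^\epsilon\left(\|u\|_2+P^n\|u\|_1\right),\label{sp1}\\
\frac1{|\cP|}\sum_{p\in\cP}\|B_pu\|_2^2&\ll T^\epsilon\left(P^{1-2\theta}\|u\|_2^2+P^{2n}\|u\|_1^2\right).\label{sp2}
\end{align}
\end{proposition}
\begin{proof}
Decompose $u=\sum u_\pi$ over the automorphic representations. The one-dimensional ones that occur come from Dirichlet characters modulo $N$ of order dividing $n$. There are $O(T^\epsilon)$ of them, each has $\|u_\pi\|_2\leq\|u\|_1$, and their eigenvalues are at most $P^n$. They account for the terms with $\|u\|_1$.

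Since $n$ is prime, every other $\pi$ transfers to a cuspidal representation of $GL(n)$ (\cite{Ba}). Let $\mathfrak{c}(\pi)$ be its analytic conductor and $a_\pi(p)$ its normalized Hecke eigenvalues. The eigenvalue of $B_p$ is $O(1+|a_\pi(p)|^2)$. By \cite{LRS} and by \cite[Lemmas 2.1 and 2.3]{ST},
\[
|a_\pi(p)|\leq np^{1/2-\theta},\qquad\sum_{p\text{ good}}\frac{|a_\pi(p)|^2\log p}{p^{1+y}}\ll\frac1y+\log 2\mathfrak{c}(\pi)\quad(y>0).
\]
Taking $y=1/\log P$, the mean of $|a_\pi(p)|^2$ over $\cP$ or $\cQ$ is $O(\log(P\mathfrak{c}(\pi)))$.

It remains to bound $\mathfrak{c}(\pi)$. Its finite part is $\ll N^{O(1)}$. Let $(X_j)$ be an orthonormal basis of the Lie algebra, and let $\mu_\pi$ be the least eigenvalue of $1-\sum X_j^2$ on $\pi$. Then $\mu_\pi\|u_\pi\|_2^2\leq\|u_\pi\|_{H^1}^2$. The elliptic estimate, applied to a corresponding eigenvector, bounds the infinitesimal character by $O(\mu_\pi^{O(1)})$. Hence $\mathfrak{c}(\pi)\ll(T\mu_\pi)^{O(1)}$, and $\log^2(P\mathfrak{c}(\pi))\ll T^\epsilon(1+T^{-6}\mu_\pi)$. Both bounds follow on summing over $\pi$.
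\end{proof}

\section{Expansion modulo most primes}\label{s4}
We use the Bourgain--Gamburd method in the following form.

\begin{proposition}\label{BG}
For every $\alpha>0$ there exists $\alpha'=\alpha'(n,\alpha)>0$ such that the following holds for large $p$. Let $\nu$ be a probability measure on $\mathfrak{G}=PSL_n(\F_p)$ giving mass at most $p^{-\alpha}$ to every coset of every proper subgroup. Then $\|\rho(\nu)\|\leq p^{-\alpha'}$ for every non-trivial irreducible unitary representation $\rho$.
\end{proposition}
\begin{proof}
Put $\nu_0=\check\nu\ast\nu$ and $\nu_{j+1}=\nu_j\ast\nu_j$. These measures are symmetric and satisfy the same hypothesis. Suppose that $\|\nu_j\|_2^2\geq p^{1/4}/|\mathfrak{G}|$ and $\|\nu_{j+1}\|_2\geq p^{-\tau}\|\nu_j\|_2$. The weighted Balog--Szemer\'edi--Gowers lemma (\cite[Lemma 1.4.1]{Ta}) gives a set $H$ and an element $x$ with
\[
|H^3|\ll p^{O(\tau)}|H|,\quad|H|\ll p^{O(\tau)}\|\nu_j\|_2^{-2},\quad\nu_j(xH)\gg p^{-O(\tau)}.
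\]
For small $\tau=\tau(n,\alpha)$, the set $H$ generates $\mathfrak{G}$, has at least $p^{\alpha/2}$ elements, and satisfies $H^3\neq\mathfrak{G}$. The product theorem (\cite{BGT,PS}) then gives $|H^3|\geq|H|^{1+c}$, a contradiction for small $\tau$.

Thus $\|\nu_j\|_2^2\leq p^{1/4}/|\mathfrak{G}|$ for some $j\leq n^2/\tau$. Since $\dim\rho\geq(p-1)/2$, Plancherel's formula gives $\|\rho(\nu_j)\|^2\ll p^{-3/4}$. Finally, $\|\rho(\nu_j)\|=\|\rho(\nu)\|^{2^{j+1}}$.
\end{proof}

Fix a basis of the trace zero elements of $\cO$. The \emph{height} of $\gamma\in G(\Q)$ is the largest numerator or denominator, in absolute value, in the matrix of $\Ad(\gamma)$.

\begin{proposition}\label{most}
Fix $k\geq1$. Let $\mu$ be a probability measure on elements of $G(\Q)$ which have height at most $P^{5k}$ and lie in $K_p$ for all $p\in\cP$. Assume that $\mu(\gamma Z)\leq1/P$ for every $\gamma$ and every torus $Z$. Then for all but $O_k(P^{\theta/2})$ primes $p\in\cP$, one has
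\[
\|\rho(\mu)\|\ll P^{-c_1}
\]
for every unitary representation $\rho$ of $PGL_n(\F_p)$ without $PSL_n(\F_p)$-invariant vectors.
\end{proposition}
\begin{proof}
Let $m=2C_0$. Sample $\gamma_0,\dots,\gamma_m$ independently from $\mu$. Let $\Delta$ be the group generated by the $\gamma_0^{-1}\gamma_i$, and let $\Delta_p$ be its reduction modulo $p$.

If $\Delta$ is not Zariski dense then, by Proposition \ref{subgroups}, three of the $\gamma_i$ lie in one coset of a torus. Either the first two coincide, or they determine the coset. So this event has probability $O(1/P)$.

Suppose that $\Delta$ is Zariski dense. We claim that $\Delta_p\supset PSL_n(\F_p)$ for all but $O(k)$ primes of $\cP$. This is the usual quantitative form of strong approximation (compare \cite{Br}). By Burnside's theorem, the images under $\Ad$ of the words of length at most $n^4$ span the full matrix algebra. Since $\Delta$ is infinite, for any integer $C_1$ the words of length at most $C_1$ take more than $C_1$ values. Both facts survive reduction, unless $p$ divides a non-zero integer of size $P^{O(k)}$. So outside $O(k)$ primes, $\Delta_p$ acts irreducibly on $\mathfrak{sl}_n(\F_p)$ and $|\Delta_p|>C_1$.

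Let $H$ be the preimage of $\Delta_p$ in $GL_n(\F_p)$. Suppose that $p\nmid|H|$. For a suitable $C_1$, Jordan's theorem gives a normal abelian subgroup of index at most $C_1$. The trace zero part of its linear span is a proper invariant subspace, so the subgroup is scalar. This contradicts $|\Delta_p|>C_1$. Thus $H$ has elements of order $p$, and by irreducibility their logarithms span $\mathfrak{sl}_n(\F_p)$. For large $p$ this forces $H\supset SL_n(\F_p)$, by \cite[Theorem B]{No}. The claim follows, and hence
\[
\sum_{p\in\cP}\mathrm{Prob}\left(\Delta_p\not\supset PSL_n(\F_p)\right)\ll_k1.
\]

Put $\alpha=\theta/(2m+2)$. If the reduction of $\mu$ gives mass at least $P^{-\alpha}$ to a coset of a proper subgroup of $PSL_n(\F_p)$, then the term of index $p$ is at least $P^{-\theta/2}$. This happens for $O_k(P^{\theta/2})$ primes. For any other prime, split $\mu$ along the at most $n$ cosets of $PSL_n(\F_p)$. Bound the pieces of mass less than $P^{-\alpha/2}$ trivially. Translate and normalize the others, and apply Proposition \ref{BG}.
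\end{proof}

\section{The counting lemma}\label{s5}
The only counting needed takes place inside a subfield, as in \cite{SV,To}.

\begin{proposition}\label{count}
Fix $k\geq1$. Uniformly in $x\in\mathfrak{F}$, in $\gamma_0\in G(\Q)$ and in the torus $Z$,
\[
a^{\ast2k}\left(\{g:\gamma(x,g)\in\gamma_0Z\}\right)\ll_k|\cQ|^{-k}.
\]
Moreover, for $g$ in the support of $a^{\ast2k}$, the element $\gamma(x,g)$ has height at most $P^{5k}$ and lies in $K_p$ for all $p\notin\cQ$.
\end{proposition}
\begin{proof}
The measure $a^{\ast2k}$ is the mean of $b_{q_1}\ast\dots\ast b_{q_{2k}}$ over the tuples in $\cQ^{2k}$. Fix a tuple, and let $g$ lie in the corresponding support. Then $\gamma(x,g)$ is bounded in $G(\R)$ and lies in $K_p$ for every $p$ outside the tuple. The matrix $(q_1\cdots q_{2k})^2\Ad(\gamma(x,g))$ is integral. This proves the last assertion. Note also that $\gamma(x,g)$ determines $g$ modulo $\prod K_{q_i}$.

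We claim that only $O_k(1)$ of these elements lie in $\gamma_0Z$, where $Z=E^\times/\Q^\times$. Represent the quotient of two of them by $z\in\cO\cap E$ primitive in $\cO$. Its norm is, up to sign, a product of $O(k)$ primes from the tuple. This leaves $O_k(1)$ possibilities for the ideal generated by $z$ in the ring of integers of $E$. The conjugates of $z$ have comparable absolute values. So two such $z$ generating the same ideal differ by a unit with bounded conjugates, and there are $O(1)$ of those, uniformly in $E$. This proves the claim.

Convolution by $b_q$ has norm $O(1)$ on $\ell^2(G_q/K_q)$, because the Plancherel measure is supported on tempered representations. Hence $\|b_q^{\ast j}\|_\infty\ll_j1$. Also $\|b_q\|_\infty\leq1/q$. If exactly $r$ primes occur only once in the tuple, the density of the convolution is therefore $O_k(P^{-r})$. There are $O_k(|\cQ|^{k+r/2})$ such tuples. Summing over $r$ and dividing by $|\cQ|^{2k}$ gives the result.
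\end{proof}

\section{A bound for the number of Hecke squares}\label{s6}
For $u\geq0$ on $X$, define
\[
\cS(u)=\iiint\sqrt{u(x)\,u(xg)\,u(xt)\,u(xgt)}\;db(t)\,da(g)\,dx.
\]
\begin{proposition}\label{squares}
If $u$ is regular, $\|u\|_2\leq1$ and $\|u\|_1\leq P^{-2n}$, then $\cS(u)\ll P^{-c_2\delta}$.
\end{proposition}

\subsection{Preliminary steps}
We work with functions on $X$ taking values in $L^2(b)$, and write $|\cdot|$ for the norm of that space. The operator $A$ acts on them through the variable $x$. Put
\[
\xi'(x)(t)=\sqrt{u(x)u(xt)},\qquad\xi(x)(t)=\xi'(x)(t)\,\mathbf{1}_{u(xt)\geq u(x)}.
\]
The symmetry $(x,t)\mapsto(xt,t^{-1})$ shows that $\cS(u)\leq2\ip{\xi}{A\xi'}$.

By \eqref{sp1}, $\|Bu\|_2$ and $\|A^2u\|_2$ are $O(T^\epsilon)$. The function $|\xi'|=(uBu)^{1/2}$ is regular, with $L^2$-norm $O(T^\epsilon)$ and $L^1$-norm at most $P^{-n}$. So $\|A\xi'\|_2\leq\|A|\xi'|\|_2\ll T^\epsilon$.

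Let $M\geq1$ be a parameter and $\Omega=\{x:u(x)>0,\ A^2u(x)\leq Mu(x)\}$. We discard two parts of $\xi$. The part with $x\notin\Omega$ has squared norm at most
\[
M^{-1}\ip{A^2u}{Bu}\ll T^\epsilon M^{-1}.
\]
By \eqref{sp2}, the part where $t\in G_p$ and $B_pu(x)>P^{1-\theta}u(x)$ has squared norm at most
\[
\frac{P^{\theta-1}}{|\cP|}\sum_{p\in\cP}\|B_pu\|_2^2\ll T^\epsilon P^{-\theta}.
\]

Next we discretize. Partition $\mathfrak{F}$ into $T^{O(1)}$ \emph{cells}, each the product of a set of diameter at most $T^{-3}$ in $\mathfrak{F}_\infty$ and a coset of $K(N)$. In each cell $C$, choose a point $x_C$ whose components at the good primes are trivial. For $x\in C$, $p\in\cP$ and $t\in G_p$, \eqref{reg} gives
\[
e^{-1}u(x_Cx_pt)\leq u(xt)\leq e\,u(x_Cx_pt),
\]
where $x_p\in K_p$ is the component of $x$ at $p$. If $B_pu(x_C)\leq e^2P^{1-\theta}u(x_C)$, define on the support of $b_p$
\[
\zeta_{C,p}(t)=\sqrt{u(x_C)u(x_Ct)}\;\mathbf{1}_{u(x_Ct)\geq e^{-2}u(x_C)}.
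\]
Otherwise put $\zeta_{C,p}=0$. In $L^2(b_p)$, one has
\begin{equation}\label{single}
\|\zeta_{C,p}\|^2\ll P^{1-\theta}u(x_C)^2.
\end{equation}
Set $\zeta(x)(t)=\zeta_{C,p}(x_pt)$ for $x\in C$ and $t\in G_p$. What remains of $\xi$ is at most $e\mathbf{1}_\Omega\zeta$. Also $\zeta\leq e\xi'$, so $\|\zeta\|_2\ll T^\epsilon$. We have shown that
\begin{equation}\label{red}
\cS(u)\ll T^\epsilon\left(M^{-1/2}+P^{-\theta/2}+\|A(\mathbf{1}_\Omega\zeta)\|_2\right).
\end{equation}

The functions $\zeta_{C,p}$ are sparse, even after reduction modulo $p$. To see this, let $\bar\zeta_{C,p}(y)$ be the $L^2(b_p)$-norm of $\zeta_{C,p}$ on the fibre of \eqref{flag} above $y\in Y_p$. Each coset $tK_p$ in the support of $\zeta_{C,p}$ contributes at least $e^{-2}b_p(t)u(x_C)$ to $B_pu(x_C)$. The support therefore contains $O(P^{(n+1)/2-\theta})$ cosets from the first two double cosets and $O(P^{n-\theta})$ from the third. Since $n\geq3$, the support of $\bar\zeta_{C,p}$ has density $O(P^{-\theta})$ in each of the three orbits. By the Cauchy--Schwarz inequality, the projection $\Pi$ onto the $PSL_n(\F_p)$-invariant vectors of $\ell^2(Y_p)$ satisfies
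\begin{equation}\label{sparse}
\|\Pi\bar\zeta_{C,p}\|\ll P^{-\theta/2}\|\zeta_{C,p}\|.
\end{equation}

\subsection{The core of the proof of Proposition \ref{squares}}
The operator $\cM=M^{-1}\mathbf{1}_\Omega A^2\mathbf{1}_\Omega$ is positive semidefinite and has a non-negative kernel. It satisfies $\cM u\leq u$, so $\|\cM\|\leq1$ by Schur's test. For any integer $k\geq1$, the spectral theorem and H\"older's inequality give
\begin{equation}\label{power}
\|A(\mathbf{1}_\Omega\zeta)\|_2^2=M\ip{\cM\zeta}{\zeta}\ll T^\epsilon M\ip{\cM^k\zeta}{\zeta}^{1/k}.
\end{equation}

Write $\cM^k\zeta(x)=\int\zeta(xg)\,dm_x(g)$ with $0\leq m_x\leq a^{\ast2k}$. For $x\in C$ and a cell $C'$, restrict $m_x$ to those $g$ with $\gamma(x,g)^{-1}xg\in C'$. Let $\mu_{x,C'}$ be the image of this measure under $g\mapsto\gamma(x,g)$, and let $w(x,C')$ be its mass. For $p\in\cP$, the component at $p$ of $\gamma^{-1}xg$ is $\gamma^{-1}x_p$. Therefore
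\begin{equation}\label{expand}
\ip{\cM^k\zeta}{\zeta}=\sum_{C,C'}\int_C\frac1{|\cP|}\sum_{p\in\cP}\sum_{\gamma}\mu_{x,C'}(\gamma)\,\ip{\zeta_{C',p}(\gamma^{-1}\cdot)}{\zeta_{C,p}}\,dx.
\end{equation}

The pairs $(x,C')$ with $w(x,C')<P^{1-k/2}$ contribute $O(T^{O(1)}P^{1-k/2})$. We take $k=\lceil C_2/\delta\rceil$ with $C_2$ large enough that this is $O(1/P)$.

For any other pair, Proposition \ref{count} shows that $\mu_{x,C'}/w(x,C')$ satisfies the hypotheses of Proposition \ref{most}. By the Cauchy--Schwarz inequality on the fibres of \eqref{flag}, replacing $\zeta$ by $\bar\zeta$ can only increase the inner product in \eqref{expand}. If $p$ is not exceptional for this pair, Proposition \ref{most} and \eqref{sparse} bound the sum over $\gamma$ by
\[
\ll w(x,C')\left(P^{-c_1}+P^{-\theta}\right)\|\zeta_{C',p}\|\,\|\zeta_{C,p}\|.
\]
By \eqref{single}, the $O(P^{\theta/2})$ exceptional primes contribute
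\[
\ll w(x,C')\,P^{-\theta/3}u(x_{C'})u(x_C)
\]
to the mean over $p$. Applying the Cauchy--Schwarz inequality in $p$ and summing, we get
\[
\ip{\cM^k\zeta}{\zeta}\ll P^{-1}+\left(P^{-c_1}+P^{-\theta}\right)\ip{\cM^k|\zeta|}{|\zeta|}+P^{-\theta/3}\ip{\cM^ku}{u}\ll P^{-c_3}.
\]
Choose $M=P^{c_3/(2k)}$. Then \eqref{red} and \eqref{power} give $\cS(u)\ll T^\epsilon(P^{-c_3/(4k)}+P^{-\theta/2})$, which proves Proposition \ref{squares}.\qed

\section{End of the proof of Theorem \ref{thA}}\label{s7}
We prove Theorem \ref{thA} with $|\Phi|$ replaced by any subeigenfunction $h$ of complexity at most $T$ with $\|h\|_2=1$. This suffices by \eqref{sub}, and the extra generality is used in Section \ref{s8}.

\subsection{Extracting a concentrated function}
Put $h_1=(h-T^{\delta/2})_+$ and $h_2=(h-T^\delta)_+$. Then
\[
\|h_1\|_1\leq T^{-\delta/2}=P^{-4n}.
\]
Moreover $Bh_1\geq h-P^nT^{\delta/2}$ and $Bh_1\geq0$, so $Bh_1\geq h_2$.

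For a function $v$ on $X$, let $v^\sharp(x)$ be the mean of $v(xg)$ against the probability density on $G(\R)$ proportional to $e^{-T^2d(g)}$. This operation preserves inequalities and commutes with $A$ and $B$. If $v\geq0$ then $v^\sharp$ satisfies \eqref{reg} with $T^2$ in place of $T^3$. The complexity hypothesis gives $\|h_2^\sharp-h_2\|_2\ll1/T$. Set
\[
\kappa=\tfrac12\|h_2^\sharp\|_2^2.
\]
We will show that
\begin{equation}\label{goal}
\kappa\ll T^{-c\delta^3}.
\end{equation}
Since $\int_Sh^2\leq2T^{2\delta}\vol(S)+2\|h_2\|_2^2$, Theorem \ref{thA} follows from \eqref{goal} with $\delta/3$ in place of $\delta$. We may assume that $\kappa\geq P^{-1/4}$.

The next step is the analogue of passing to a subgraph of large minimum degree. Let $\mathcal{E}(v)=\ip{Bv}{v}-\kappa\|v\|_2^2$ and
\[
f_0=h_1^\sharp,\qquad f_{j+1}=\min\left(f_j,\kappa^{-1}Bf_j\right).
\]
One has $\mathcal{E}(f_0)\geq\ip{h_2^\sharp}{h_1^\sharp}-\kappa\geq\kappa$. On the support of $v=f_j-f_{j+1}\geq0$, one has $Bf_j=\kappa f_{j+1}$. Hence
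\[
\mathcal{E}(f_{j+1})-\mathcal{E}(f_j)=\ip{Bv}{v}+\kappa\|v\|_2^2\geq0.
\]
The decreasing limit $f$ of the $f_j$ satisfies \eqref{reg} with $T^2$, and
\begin{equation}\label{core}
0\leq f\leq h_1^\sharp,\qquad Bf\geq\kappa f,\qquad\ip{Bf}{f}\geq\kappa.
\end{equation}
Put $F=Af$. By \eqref{sp1}, $\|Bf\|_2$ and $\|F\|_2$ are $O(T^\epsilon)$, so $\|f\|_2\gg\kappa T^{-\epsilon}$. Furthermore $\|F\|_1\leq P^{-3n}$ and
\begin{equation}\label{lower}
\|F\|_2\geq\ip{Af}{h^\sharp}=\ip{f}{Ah^\sharp}\geq\ip{f}{h^\sharp}\geq\|f\|_2^2\gg\kappa^2T^{-\epsilon}.
\end{equation}
Proposition \ref{squares}, applied to a multiple of $f+F$, gives
\begin{equation}\label{few}
\cS(f+F)\ll T^\epsilon P^{-c_2\delta}.
\end{equation}

\subsection{Producing Hecke squares}
We may assume $c_2\leq1$. Set
\[
R=P^{c_2\delta/2},\qquad s=\frac{c_2\delta}{16(n+1)},\qquad L=P^{(n+1)s}=P^{c_2\delta/16}.
\]
For $g$ in the support of $a$, let $r(x,g)=f(xg)/F(x)$, with $r=0$ if $F(x)=0$. Define
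\[
F_s(x)=\int r(x,g)^sf(xg)\,da(g).
\]
Since $b_q\geq1/d_q$ on its support, one has $r\leq P^{n+1}$. H\"older's inequality gives $F^{1+s}\leq P^{ns}A(f^{1+s})$. Hence
\[
r^s\leq L,\qquad L^{-1}F\leq F_s\leq LF.
\]
The function $F_s=F^{-s}A(f^{1+s})$ is regular. By \eqref{lower}, $P^n\|F_s\|_1\leq\|F_s\|_2$, so \eqref{sp1} gives $\|BF_s\|_2\ll T^\epsilon\|F_s\|_2$.

Using $Bf\geq\kappa f$ at the point $xg$, we obtain
\begin{equation}\label{strip}
\kappa\|F_s\|_2^2\leq\iiint F_s(x)\,r(x,g)^s\,f(xgt)\;db(t)\,da(g)\,dx.
\end{equation}
We split this integral by comparing the opposite edges $(x,xg)$ and $(xt,xtg)$.

Where $r(xt,g)\geq R\,r(x,g)$, bound $r(x,g)^s$ by $R^{-s}r(xt,g)^s$ and integrate over $g$. Since $g$ and $t$ commute, this region contributes at most
\[
R^{-s}\ip{F_s}{BF_s}\ll T^\epsilon R^{-s}\|F_s\|_2^2.
\]

In the other region, $F(x)f(xgt)\leq R\,F(xt)f(xg)$. The integrand is then at most
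\[
L^2F(x)f(xgt)\leq L^2R^{1/2}\sqrt{F(x)f(xg)F(xt)f(xgt)}.
\]
So this region contributes at most $L^2R^{1/2}\cS(f+F)$.

Divide \eqref{strip} by $\|F_s\|_2^2\gg L^{-2}\kappa^4T^{-\epsilon}$ and use \eqref{few}. This gives
\[
\kappa\ll T^\epsilon\left(R^{-s}+\kappa^{-4}P^{-c_2\delta/2}\right).
\]
As $R^{-s}=T^{-c\delta^3}$ and $P^{-c_2\delta/2}=T^{-c\delta^2}$, this proves \eqref{goal} and Theorem \ref{thA}.\qed

\subsection{Proof of Corollary \ref{corB}}
The set where $|\Phi|>T^\delta$ has volume at most $T^{-\delta}$, so it carries mass $O(T^{-c\delta^3})$. Hence $\|\Phi\|_1\gg T^{-\delta}$ for every $\delta$.

For integers $0\leq j\leq\sigma^{-1/2}$, the range $T^{j\sqrt\sigma}<|\Phi|\leq T^{(j+1)\sqrt\sigma}$ contributes
\[
\ll_\sigma T^{\sigma^{3/2}(j+1-cj^3)}\leq T^{C\sigma^{3/2}}
\]
to $\int|\Phi|^{2+\sigma}$. The range $|\Phi|\leq1$ contributes at most $1$. By Sobolev's inequality, $\|\Phi\|_{2+\sigma_1}\ll T^{O(1)}$ for some $\sigma_1=\sigma_1(n)>0$. The range $|\Phi|>T$ has mass $O(T^{-c})$, so by interpolation it contributes $O(1)$ for small $\sigma$.\qed

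\section{Proofs of Theorems \ref{thC} and \ref{thD}}\label{s8}
\subsection{Wave packets}
Let $\mathfrak{g}=\mathfrak{k}\oplus\mathfrak{p}$ be the Cartan decomposition, and choose the orthonormal basis $(X_j)$ adapted to it. Let $w_r$ be the $L^2$-normalized dilate, supported in $|Y|\leq r$, of a fixed real radial bump function on $\mathfrak{g}$. For $\psi$ smooth on $X$, or smooth and compactly supported on $G(\R)$, put
\[
W\psi(x,\xi)=\int_{\mathfrak{g}}\psi(xe^Y)w_r(Y)e^{-i\ip{\xi}{Y}}\,dY\qquad(\xi\in\mathfrak{g}).
\]
With the dual measure $d\xi$, Plancherel's formula gives
\begin{equation}\label{planch}
\int|W\psi(x,\xi)|^2\,d\xi=\int|\psi(xe^Y)|^2w_r(Y)^2\,dY,
\end{equation}
so $W$ is an isometry. Both $(X_j\psi)(xe^Y)$ and the derivative of $\psi(xe^Y)$ along $X_j$ in $x$ differ from its derivative in $Y_j$ by $O(r|\nabla\psi(xe^Y)|)$. Integration by parts therefore gives, in $L^2(dx\,d\xi)$,
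\begin{equation}\label{symbol}
\|W(X_j\psi)-i\xi_jW\psi\|+\|X_jW\psi-i\xi_jW\psi\|\ll r^{-1}\|\psi\|_2+r\|\nabla\psi\|_2.
\end{equation}
Also $\|X_jW\psi\|\ll\|\nabla\psi\|_2$.

Now let $\Phi$ be a normalized Hecke--Maass form with large eigenvalue $\lambda=\Lambda^2$, and let $r\leq\Lambda^{-1/2}$. Each $W\Phi(\cdot,\xi)$ is a Hecke eigenfunction. Apply \eqref{symbol} twice to the equation $\sum_{X_j\in\mathfrak{p}}X_j^2\Phi=-\Lambda^2\Phi$. On $|\xi_{\mathfrak{p}}|\leq\Lambda/2$, it shows that $(\Lambda^2-|\xi_{\mathfrak{p}}|^2)W\Phi$ has norm $O(\Lambda/r)$. Thus
\begin{equation}\label{low}
\|\mathbf{1}_{|\xi_{\mathfrak{p}}|\leq\Lambda/2}\,W\Phi\|\ll(r\Lambda)^{-1}.
\end{equation}

\subsection{Proof of Theorem \ref{thC}}
We combine Theorem \ref{thA} with velocity averaging, in the spirit of \cite{GLPS}. Take $r=\Lambda^{-1+\beta/2}$, and let $R\leq1/r$ be a power of $2$. Let $\omega_R$ be an $L^2$-normalized real bump function on $G(\R)$ at scale $1/R$, invariant under conjugation by $SO(n)$. Put
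\[
\Psi_\xi(x)=\int|W\Phi(xg,\xi)|^2\omega_R(g)^2\,dg,\qquad\varrho_R=\int\Psi_\xi\,d\xi.
\]
Then $\varrho_R$ is $SO(n)$-invariant and $\int\|\Psi_\xi\|_1d\xi=1$. By \eqref{sub} and Minkowski's inequality, $\Psi_\xi^{1/2}$ is a subeigenfunction. It has complexity $O_N(R)$, because a translation can be moved onto $\omega_R$.

We first show that $\Psi_\xi$ varies slowly in the direction $\xi_{\mathfrak{p}}$. Since $W\Phi(\cdot,\xi)$ is a Casimir eigenfunction with real eigenvalue,
\[
\sum_j\pm X_j\operatorname{Im}\left(\overline{W\Phi}\,X_jW\Phi\right)=0,
\]
with the sign $+$ on $\mathfrak{p}$ and $-$ on $\mathfrak{k}$. By \eqref{symbol} and $\mathfrak{k}\Phi=0$, the derivative of $|W\Phi|^2$ along $\xi_{\mathfrak{p}}$ equals $\sum_jX_je_j$, where each $e_j$ has norm $O(1/r)$ in $L^1(dx\,d\xi)$. The left and right derivatives of $\omega_R^2$ along a unit vector have $L^1$-norm $O(R)$, and they differ by $O(1)$ in $L^1$. With $H_\xi=\xi_{\mathfrak{p}}/|\xi_{\mathfrak{p}}|$, we deduce that
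\begin{equation}\label{transport}
\int_{|\xi_{\mathfrak{p}}|>\Lambda/2}\|H_\xi\Psi_\xi\|_1\,d\xi\ll1+R\Lambda^{-\beta/2}.
\end{equation}
Let $\tau=R^{-1+\beta/4}$ and
\[
\cA_\xi v(x)=\int_{SO(n)}\frac1\tau\int_0^\tau v(xke^{yH_\xi})\,dy\,dk.
\]
By \eqref{low} and \eqref{transport}, $\varrho_R$ differs from $\int_{|\xi_{\mathfrak{p}}|>\Lambda/2}\cA_\xi\Psi_\xi\,d\xi$ by $O(R^{-\beta/4})$ in $L^1$.

The operator $\cA_\xi$ is smoothing. Indeed, $\cA_\xi\cA_\xi^\ast$ multiplies a Maass form of parameter $\nu$ by
\[
\tau^{-2}\int_0^\tau\!\!\int_0^\tau\varphi_\nu\bigl(e^{(y-y')H_\xi}\bigr)\,dy\,dy'\ll(1+\tau|\nu|)^{-1/2}.
\]
Here we used the bound $\varphi_\nu(e^H)\ll(1+|\nu||H|)^{-1/2}$ for the spherical function, valid for bounded $H$ (\cite[Theorem 2]{BP}). Splitting the spectrum at $|\nu|=R^{1-\beta/20}$ gives
\[
\|\cA_\xi v(\cdot\,g)-\cA_\xi v\|_2\ll R^{-\beta/20}\|v\|_2\qquad\text{for }d(g)\ll1/R.
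\]
By the form of Theorem \ref{thA} proved in Section \ref{s7}, the part of $\Psi_\xi$ where $\Psi_\xi>R^{\beta/20}\|\Psi_\xi\|_1$ has $L^1$-norm $O(R^{-c\beta^3}\|\Psi_\xi\|_1)$. The remaining part has $L^2$-norm at most $R^{\beta/40}\|\Psi_\xi\|_1$. Hence, for some $0<\eta=\eta(n,\beta)\leq\beta/40$,
\begin{equation}\label{cont}
\|\varrho_R(\cdot\,g)-\varrho_R\|_1\ll R^{-\eta}\qquad\text{for }d(g)\ll1/R.
\end{equation}

Radial averaging operators commute on $SO(n)$-invariant functions. So smoothing $\varrho_R$ by $\omega_{2R}^2$ and smoothing $\varrho_{2R}$ by $\omega_R^2$ give the same function, and \eqref{cont} yields $\|\varrho_R-\varrho_{2R}\|_1\ll R^{-\eta}$. Summing, $\|\varrho_R-\varrho_{R_0}\|_1\ll R^{-\eta}$, where $R_0$ is the largest admissible value of $R$.

By \eqref{planch}, $\varrho_{R_0}$ is a radial average of $|\Phi|^2$ at scale $O(r)$. For $s\geq\Lambda^{-1+\beta}$, it follows that
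\[
\|\mathrm{Av}_s(|\Phi|^2-\varrho_{R_0})\|_1\ll r/s\leq s^{\beta/2}.
\]
Comparing with $\varrho_R$ for $R\asymp1/s$ and using \eqref{cont} gives $\|\mathrm{Av}_s\varrho_{R_0}-\varrho_{R_0}\|_1\ll s^\eta$. Thus $\mathrm{Av}_s|\Phi|^2$ is within $O(s^\eta)$ of $\varrho_{R_0}$, which does not depend on $s$.\qed

\subsection{Proof of Theorem \ref{thD}}
Put $\Lambda=\max(1,\sqrt\lambda)$ and $T=\Lambda V$. Let $\varphi$ be the spherical function attached to $\Phi$. Fix a smooth compactly supported bi-$SO(n)$-invariant function $0\leq\chi\leq1$, equal to $1$ near the identity. Put $\psi=\chi\varphi$ and $I=\int\chi|\varphi|^2$. For $x\in\mathfrak{F}$, the mean value property gives
\begin{equation}\label{mean}
I\,\Phi(x)=\int_{G(\R)}\Phi(xg)\overline{\psi(g)}\,dg.
\end{equation}
One has $\|\psi\|_2^2\leq I$. Since $|\nabla\chi|^2\ll\chi$, integration by parts gives $\|\nabla\psi\|_2^2\ll\Lambda^2I$. The estimate behind the local bound of \cite{Sa} is $I\gg\Lambda^{-n(n-1)/2}$. It follows by pairing $\varphi$ with the usual test function of small support, whose spherical transform is $\gg1$ at $\varphi$ and whose squared $L^2$-norm is $O(\Lambda^{n(n-1)/2})$. It therefore suffices to bound \eqref{mean} by $O(T^{-c}(VI)^{1/2})$.

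For $Q$ inside a fixed compact subset of $G(\R)$ and any $J$-invariant function $v$,
\begin{equation}\label{unfold}
\int_Q|v(xg)|^2dg\ll V\int_{xQJ}|v|^2,\qquad\vol(xQJ)\ll\vol(Q)/V.
\end{equation}
If $\Lambda\leq V$, take $Q=\operatorname{supp}\chi$. Then $\vol(xQJ)\ll T^{-1/2}$, and Theorem \ref{thA} gives the required bound.

If $\Lambda>V$, take $r=\Lambda^{-1/2}$ and write \eqref{mean} as $\iint W\Phi(xg,\xi)\overline{W\psi(g,\xi)}\,dg\,d\xi$. Fix a non-zero $Y_0\in\mathfrak{k}$. Since $\psi$ is left-$SO(n)$-invariant, it is killed by the vector field $g\mapsto\Ad(g^{-1})Y_0$. Freezing the coefficients of this field at scale $r$ and using \eqref{symbol} gives
\[
\left\|\ip{\xi}{\Ad(g^{-1})Y_0}\,W\psi\right\|\ll(\Lambda I)^{1/2}.
\]
The region where $|\ip{\xi}{\Ad(g^{-1})Y_0}|>\Lambda^{3/4}$ therefore contributes $O(\Lambda^{-1/4}(VI)^{1/2})$. The same bound holds for $|\xi|\leq\Lambda/2$, by \eqref{low}. It also holds for those $\xi$ at which $W\Phi(\cdot,\xi)$ does not have complexity at most $T^2$, since $\|\nabla W\Phi\|\ll\Lambda$.

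For each remaining $\xi$, the variable $g$ is confined to the set where
\[
\left|\ip{\xi/|\xi|}{\Ad(g^{-1})Y_0}\right|\leq2\Lambda^{-1/4}.
\]
Since $\Ad$ is irreducible, these matrix coefficients form a compact family of non-zero polynomials of bounded degree on $SL_n(\R)$. Within a fixed compact set, the above set thus has volume $O(\Lambda^{-c})$. By \eqref{unfold} and Theorem \ref{thA}, the integral of $|W\Phi(xg,\xi)|^2$ over it is $O(T^{-c}V\|W\Phi(\cdot,\xi)\|_2^2)$. Integrating over $\xi$ and applying the Cauchy--Schwarz inequality completes the proof.\qed

\end{document}
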